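\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dom}{\mathrm{dom}\,}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}

\title{Lower Bounds for Deterministic Dynamic Dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hash tables support insertions and membership queries in linear space and
constant expected time. Whether a deterministic structure can do the same has
been open for over thirty years, with lower bounds known only for restricted
families of structures. We prove that it cannot, in the cell probe model. For
$n$ keys from a universe of size $n^{1+\Omega(1)}$, logarithmic words and
near-linear space, the worst-case time is $\Omega(\lg\lg n/\lg\lg\lg n)$ and the
amortized time is $\Omega(\sqrt{\lg\lg n/\lg\lg\lg n})$. More generally, we
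determine for which universe sizes, word sizes and space bounds constant
amortized time can be achieved without randomization.
\end{abstract}

\section{Introduction}

Few data structures are used as widely as the dictionary. It maintains a set $X$
of at most $n$ keys from a universe $[1,U]$, initially empty, under at least two
operations:
\begin{itemize}
\item $insert(x)$ adds $x$ to $X$; and
\item $member(x)$ tells whether $x\in X$.
\end{itemize}
We write $U=n\sigma$, and consider structures that occupy $S$ cells of $w$ bits.

A static set can be stored in $O(n)$ cells and queried in constant time
\cite{FKS84}. With randomization, updates also take constant time, in
expectation \cite{DKM94} or with high probability \cite{DM90}. On polynomial
universes, Kuszmaul \cite{Kus22} lowered the failure probability to
$n^{-n^{1-\beta}}$, for any constant $\beta>0$.

Deterministic solutions are slower. In linear space, Hagerup et al.\
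\cite{HMP01} keep constant query time at the price of $O(n^\beta)$ time per
update. Andersson and Thorup \cite{AT07} perform both operations in worst-case
time $O(\lg\lg n\cdot\lg\lg U/\lg\lg\lg U)$. Constant time is known in two
extreme situations. Tries achieve it when $\sigma=(S/n)^{O(1)}$, and the dynamic
fusion trees of P\v{a}tra\c{s}cu and Thorup \cite{PT14} achieve it when
$n=w^{O(1)}$.

Much less is known about lower bounds. Dietzfelbinger et al.\ \cite{DKM94} proved
a logarithmic bound for a class of deterministic hashing schemes on very large
universes. Sundar \cite{Sun91} took the word size into account, and proved a
roughly doubly logarithmic amortized bound in a multilevel hashing model. Both
results restrict how the set is represented. The cell probe bounds of Li et al.\
\cite{LLYZ23} have no such restriction, but they concern space very close to the
information-theoretic minimum. Whether an arbitrary deterministic dictionary can
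work in constant time, in linear or even polynomial space, is the question behind
Sundar's paper. Deterministic dictionaries also appear among the open problems
of P\v{a}tra\c{s}cu \cite{Tho13}. To our knowledge, no superconstant lower bound
was known, even for worst-case time.

We answer this question in the negative. Our results depend on the quantity
\[
\Lambda=\min\left(\frac{\lg n}{\lg w},\ \frac{\lg\sigma}{\lg(wS/n)}\right).
\]
It is $\lg^{\Omega(1)}n$ in the usual setting $w=\Theta(\lg n)$,
$U=n^{1+\Omega(1)}$, $S=n\lg^{O(1)}n$. It is also $\lg^{\Omega(1)}n$ for any
polynomial space if $w=\lg U=\Theta(\lg^2n)$. Our contributions are as follows.

\begin{enumerate}
\item If queries probe at most $t$ cells and insertions change at most $u$ cells,
then $t\lg(2tu)=\Omega(\lg\Lambda)$. This holds even if insertions may read the
whole memory for free.
\item If the operations take amortized time $u$, then
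$u^2\lg(2u)=\Omega(\lg\Lambda)$. Here the queries may be amortized too, and may
reorganize the structure.
\item A randomized constant-time dictionary of near-linear size on a polynomial
universe must fail with probability at least $2^{-n^{1-\beta}}$, for some
constant $\beta>0$. Thus the guarantee of Kuszmaul \cite{Kus22} has the best
possible form.
\item Deterministic constant amortized time is achievable in $O(S)$ cells if and
only if $\Lambda=O(1)$. That is, tries and fusion trees already cover all the
cases where it is possible.
\end{enumerate}
Table~\ref{tab} places the new bounds next to the known upper bounds.

\begin{table}[t]
\caption{Bounds for $w=\Theta(\lg n)$, $U=n^{1+\Theta(1)}$ and linear space. The
lower bounds refer to the slower of the two operations.}
\label{tab}
\begin{center}\small
\begin{tabular}{l|l|c|c}
source & kind & $member$ & $insert$\\ \hline
\cite{DKM94} & randomized & $O(1)$ & $O(1)$ expected amortized\\
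\cite{HMP01} & deterministic & $O(1)$ & $O(n^\beta)$\\
\cite{AT07} & deterministic, worst case &
  \multicolumn{2}{c}{$O((\lg\lg n)^2/\lg\lg\lg n)$}\\ \hline
Theorem~\ref{thm:worst} & deterministic, worst case &
  \multicolumn{2}{c}{$\Omega(\lg\lg n/\lg\lg\lg n)$}\\
Theorem~\ref{thm:amort} & deterministic, amortized &
  \multicolumn{2}{c}{$\Omega(\sqrt{\lg\lg n/\lg\lg\lg n})$}
\end{tabular}
\end{center}
\end{table}

We adopt the density-aware viewpoint that Belazzougui and Navarro \cite{BN15} used to bound the
time of $rank$ queries on sequences. They regard keys from a universe of size
$n\sigma$ as points in a matrix with $n$ columns. They remap the columns so that
empty ones vanish and every other one is repeated once per point. Then they apply
the density-aware predecessor bound \cite{PT06}, which is governed by
$\lg\sigma/\lg w$. No such fixed reduction can work for membership, as hash tables
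are fast on any fixed input. Our proof has a similar remapping step, but lets the dictionary define the matrix: a
column will be the set of keys that send a given probe to the same cell.
Remapping these columns makes keys collide. It uses up a part of $\lg\sigma$ that
depends on $\lg(wS/n)$ instead of $\lg S$, so it can be repeated many times even
on a polynomial universe.

We borrow several other ideas. Phases of decreasing size come from Fredman and
Saks \cite{FS89}. Treating popular and unpopular cells separately follows the
cell-probe elimination of P\v{a}tra\c{s}cu and Thorup \cite{PT06}, and remapping
is a relative of cell sampling \cite{PTW10}. Comparing positive with negative
queries is the basis of the lower bounds for buffered dictionaries
\cite{VZ10,IP12}. The count over scales in Section~\ref{sec:one} resembles the
bit-probe bounds for the greater-than problem \cite{Fre82,MPP05}.

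We work in the cell probe model \cite{Yao81}, with $S\ge n$ and
$w\ge\max(2,\lg S)$. The initial memory is arbitrary but fixed, and nothing else
is kept between operations. A query chooses each probe, and its answer, as a
function of the key and of the contents read so far. The bounds $t$ and $u$ are
positive integers. We never use deletions, and we skip the insertion of any key
that is already present.

Section~\ref{sec:remap} develops the remapping step, and Section~\ref{sec:lb} uses
it to prove the worst-case bound. Section~\ref{sec:ext} handles amortization and
randomization. Section~\ref{sec:ub} gives the matching condition for constant
time, and Section~\ref{sec:concl} lists what remains open.

\section{Remapping the Columns} \label{sec:remap}

Our adversary holds a \emph{current distribution} on the universe, initially the
uniform one. It alternates between inserting keys drawn from this distribution
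and replacing the distribution by a narrower one. This section describes the
second kind of step.

\subsection{Notation and Parameters}

By repeating probes, assume that every query makes exactly $t$ of them. For a
memory content $M$, let $pr^M_h(x)$ be the address of the $h$th probe of
$member(x)$, and let $R^M(x)=\{pr^M_h(x),\ 1\le h\le t\}$. We say that $M$
\emph{accepts} $x$ if the answer is yes. These notions make sense for every $M$,
whether or not the dictionary can reach it.

A \emph{patch} $\pi$ assigns contents to a set $\dom\pi$ of cells, and its size is
$|\dom\pi|$. We write $M\oplus\pi$ for $M$ overwritten by $\pi$. A patch of size at
most $K$ can be described in $3wK$ bits. We will use the following fact often.

\begin{quote}
$(*)$ If $M$ and $M'$ agree outside a set $D$ of cells, then a query runs
identically on both until it first probes $D$. Thus it probes $D$ on both or on
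neither. In the former case the first such cell is the same, and in the latter the
answer is the same.
\end{quote}

Let $v$ be an integer that will bound the number of cells changed per key drawn.
For worst-case bounds, $v=u$. Let $B$ be the least power of two with
$B\ge200\,tv\lambda^2$, where $G=B^{10t}$ and $\lambda=1+\lg G$. Define also
\[
\eps=\frac1{30t},\quad E=180t^3,\quad T=tG(2E^2)^t,\quad
\delta=\frac1{10ET},\quad P=\frac{w}{\delta^4},
\]
\[
N_1=P^3,\qquad N_{r+1}=N_r^{10E},\qquad N=N_{t+1}.
\]
Note that $v\le G\le T$ and $t\lambda\le T$. Since $B=(2tv)^{O(1)}$, both $T$ and
$\lg N/\lg w$ are $(2tv)^{O(t)}$. We will derive a contradiction from
\begin{equation}\label{eq:assume}
n\ge N^2\qquad\text{and}\qquad\sigma\ge(N^3S/n)^{T+1}.
\end{equation}

\subsection{Samples that Pass Short Tests}

A \emph{test} is a pair $(g,s)$, where $s$ is a positive integer and $g$ maps
objects to nonnegative vectors whose entries add up to at most 1. Let $\theta_g$
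be the largest entry that $g$ ever produces. For a vector $y$, let $y[W]$ be the
sum of its entries indexed by $W$. The next lemma is proved in
Appendix~\ref{sec:app}. Note that $W$ may be chosen after the sample is seen.

\begin{lemma}\label{lem:sample}
Let $Z_1,\ldots,Z_k$, with $k\ge\delta^{-4}$, be random objects from a finite set,
not necessarily independent. Fix at most $2^{\delta^3k+1}$ tests. With probability
at least $3/4$, every test $(g,s)$ and every set $W$ of at most $s$ indices satisfy
\[
\left|\frac1k\sum_{a=1}^k
\Bigl(g(Z_a)-\Ex\bigl(g(Z_a)\mid Z_1,\ldots,Z_{a-1}\bigr)\Bigr)[W]\right|
\le\sqrt{\frac{2s\theta_g}{k}}+\frac\delta2 .
\]
\end{lemma}

A function with values in $[0,1]$ is a test with a single index and $s=1$. Its
error is at most $\sqrt{2/k}+\delta/2\le\delta$.

The \emph{history} consists of the dictionary, the parameters, and everything the
adversary has done so far. Each test we use is given by one of a fixed finite list
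of formulas, whose arguments are the history before the sample and an advice
string. We call it \emph{short} for a sample of size $k$ if the advice, including
the number of the formula, has at most $\delta^3k$ bits. We use the same word for
the sets and functions from which tests are built. The short tests are known before
the sample is drawn, so Lemma~\ref{lem:sample} applies to all of them at once. In
particular, the advice may describe objects that are only chosen later.

If $k\ge PK$, then $\delta^3k\ge10ETwK$. This leaves room for $G$ patches of size
$K$ and for the few indices that our formulas need.

\subsection{The Remapping Step}

Let $\nu$ be the current distribution, $\phi$ a function from keys to cells, and
$k\ge P$ an integer. We count $\phi$ and $k$ as part of the history. Arrange the
keys in \emph{columns} according to the value of $\phi$, ignoring columns of
probability zero. Draw $k$ independent keys from $\nu$, and let $k_C$ of them fall in
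column $C$. Now keep $k_C$ copies of each column, every copy with weight $1/k$. This
gives the distribution
\[
\bar\nu=\sum_C\frac{k_C}{k}\,\nu(\,\cdot\mid C).
\]

Let $f$ be a partial function from keys to cells. Define $g(x)$ as the vector whose
entry $c$ is $\nu(f=c\mid C)$, where $C$ is the column of $x$. The sample average of
$g[W]$ is $\bar\nu(f\in W)$, and its expectation is $\nu(f\in W)$. Hence, with
probability at least $3/4$, Lemma~\ref{lem:sample} bounds their difference for all
the short pairs $(f,s)$. A set of keys is treated as a partial function with one
value.

The weight of column $C$ has been multiplied by $\gamma_C=k_C/(k\nu(C))$. Since
$\Ex\,k_C^2\le k^2\nu(C)^2+k\nu(C)$ and there are at most $S$ columns,
\[
\Ex\sum_C\bar\nu(C)\,\gamma_C\le\sum_C\left(\nu(C)+\frac1k\right)\le1+\frac Sk .
\]
So the sum is at most $2(1+S/k)$ with probability at least $1/2$. Fix the first
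sample, in some fixed order, for which both events hold. By Markov's inequality, the
columns with $\gamma_C>4(1+S/k)/\delta$ have total weight at most $\delta/2$ under
$\bar\nu$. Discard them and normalize. This changes any probability by at most
$\delta/2$, and at most doubles the remaining weights. We have proved the following.

\begin{lemma}\label{lem:remap}
Given $\nu$, $\phi$ and $k\ge P$, there is a distribution $\nu'$ such that:
\begin{enumerate}
\item[(a)] $\phi$ takes at most $k$ values on the support of $\nu'$;
\item[(b)] $\nu'(x)\le\frac8\delta\left(1+\frac Sk\right)\nu(x)$ for every key $x$;
\item[(c)] $|\nu'(A)-\nu(A)|\le2\delta$ for every short set $A$ of keys; and
\item[(d)] if $(f,s)$ is short and $\nu(f=c\mid C)\le\theta$ for all cells $c$ and
columns $C$, then $\nu'(f\in W)\le\nu(f\in W)+\sqrt{2s\theta/k}+\delta$ for every set
$W$ of at most $s$ cells.
\end{enumerate}
\end{lemma}

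To \emph{remap $\phi$ to $k$ columns} is to make $\nu'$ the current distribution. No
operation is performed on the dictionary. By (b) the support never grows, so property
(a) persists through later remappings.

The adversary will make at most $T$ remappings, all with $k\ge n/N^2$. Each multiplies
the probability of a key by at most $16N^2S/(\delta n)\le N^3S/n$. By
(\ref{eq:assume}), every distribution $\nu$ that is ever current satisfies
\begin{equation}\label{eq:thin}
\nu(A)\le(N^3S/n)^T/\sigma\le\delta\qquad\text{for every set $A$ of at most $n$ keys.}
\end{equation}

\section{Lower Bound for Membership} \label{sec:lb}

We define procedures $\mathcal A_r(K)$, called \emph{attacks}, for $1\le r\le t+1$. An
attack starts from the memory and distribution left by the preceding steps. From now on,
the keys it \emph{draws} are those it inserts, not those sampled inside remappings. A
memory is \emph{valid} for an attack if it accepts all the keys drawn in it, and accepts
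at most $n$ keys altogether.

Let $M'$ be the memory at the end of an attack, and $W$ the set of cells changed during
it. We say that $\mathcal A_r(K)$ \emph{forces $r$ probes} if the following holds.

\begin{quote}
For every patch $\pi$ of size at most $K$ such that $M'\oplus\pi$ is valid, there is a
distribution, current at some moment of the attack, under which a query on
$M'\oplus\pi$ probes at least $r$ distinct cells of $W\setminus\dom\pi$ with probability
at least $\eps_r=\eps\left(1-\frac{r-1}{2t}\right)$.
\end{quote}

The patch stands for whatever the dictionary may do later with few writes. We need only
one fact about insertions, which is immediate for $v=u$:
\begin{quote}
$(**)$ An execution of $\mathcal A_1$ that draws $L$ keys changes at most $vL$ cells.
\end{quote}

\subsection{Forcing One Probe} \label{sec:one}

Let $M$ be the memory at the start of $\mathcal A_1(K)$. The attack has at most $G$
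rounds, numbered from 0. Round $i$ consists of three steps.

\begin{enumerate}
\item Let $\nu_i$ be the current distribution. Draw a multiset $X_i$ of $KP^2$
independent keys from it, and insert them. Let $M_i$ be the resulting memory, and $W_i$
the set of cells changed since the attack began.
\item Call a patch $\pi$ of size at most $K$ \emph{quiet} if $M_i\oplus\pi$ is valid and,
for every $j\le i$, a query drawn from $\nu_j$ and run on $M_i\oplus\pi$ probes
$W_i\setminus\dom\pi$ with probability less than $\eps$. If no patch is quiet, stop.
\item Otherwise let $\pi_i$ be the first quiet patch, and let $H_i=M\oplus\pi_i$. For
$h=1,\ldots,t$, remap $pr^{H_i}_h$ to $PK$ columns.
\end{enumerate}

If the attack stops in step 2, then it forces one probe by definition. We will show that
this happens for some outcome of the draws. The adversary follows that outcome.

\paragraph*{Example}
Think of a table with a fixed hash function that spreads the universe evenly, and whose
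entries point to buckets. A small batch $X_0$ changes few entries, so a random query is
unlikely to notice it and the empty patch is quiet. Step 3 then confines the distribution
to $PK$ buckets. The next batch fills them, and now a typical negative query reads a
changed entry. There are too many of these entries for a patch to cover. In general the
dictionary may switch to other hash functions that it kept in reserve, and we must show
that it runs out of them. \hfill$\Box$

\medskip

Suppose that no outcome stops. Then the attack always makes $L=GKP^2$ draws. Regard each
draw as a pair $(j,x)$ formed by its round and its key. Apply Lemma~\ref{lem:sample} to
these $L$ pairs, with the tests that are short given the history at the start of the
attack. Fix an outcome for which its conclusion holds.

Write $R_i(x)=R^{H_i}(x)$ and $D_i=W_i\setminus\dom\pi_i$. The memories $H_i$ and
$M_i\oplus\pi_i$ agree outside $D_i$. By $(*)$ and quietness,
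\begin{equation}\label{eq:quiet}
\nu_j\{x,\ R_i(x)\cap D_i\ne\emptyset\}<\eps\qquad\text{for all } j\le i.
\end{equation}
Let $Y$ collect, for every remapping in step 3, the values that its function takes on the
resulting support. Then $|Y|\le TPK$, and $R_b(x)\subseteq Y$ whenever $b<j$ and
$x\in X_j$.

\paragraph*{Two experiments}
Cut $[0,G)$ into \emph{$\ell$-blocks} of $B^\ell$ consecutive rounds, for
$0\le\ell\le10t$. Choose $\ell\in[1,10t]$ and $j\in[0,G)$ uniformly and independently, and
then choose $i$ uniformly in the $\ell$-block of $j$. Thus $i$ is independent of $\ell$,
and $j\le i$ holds with probability at least $1/2$ by symmetry. Finally choose a key $x$.
In the \emph{real} experiment $x$ is uniform in $X_j$, and in the \emph{ideal} experiment
it is drawn from $\nu_j$.

Lemma~\ref{lem:sample} compares precisely the means of a test $g(j,x)$ in these two
experiments. In particular, take a short event on $(\ell,j,i,x)$, and use as a test its
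probability given $(j,x)$. Its real probability then exceeds its ideal probability by at
most $\delta$.

The \emph{birth} of a cell $c\in R_i(x)$ is the least $b$ such that $c\in R_b(x)$. We call
$c$ \emph{near} if its birth is in the $(\ell-1)$-block of $i$. We call it \emph{far} if
its birth is in the $\ell$-block of $i$ but it is not near. Consider four events:
\begin{enumerate}
\item[(E1)] $j\le i$ and $H_i$ accepts $x$;
\item[(E2)] $j\le i$ and $R_i(x)$ meets $D_i\cap Y$;
\item[(E3)] $R_i(x)$ contains a far cell; and
\item[(E4)] $j\le i$ and $R_i(x)\cap D_i$ contains a near cell.
\end{enumerate}
In the real experiment, one of them occurs whenever $j\le i$. Indeed, $M_i\oplus\pi_i$ is
valid and so accepts $x$. If $H_i$ does not, then by $(*)$ there is a cell
$c\in R_i(x)\cap D_i$. Let $b\le i$ be its birth. If $b<j$, then $c\in Y$. Otherwise
$j\le b\le i$, so $b$ is in the $\ell$-block of $i$, and $c$ is near or far.

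\paragraph*{The first three events}
These events are described by the $G$ patches $\pi_i$ and the $G$ sets $D_i\cap Y$. This
takes at most $3wGK+3wGTPK$ bits, whereas $\delta^3L=10E\cdot wGTPK$. So they are short,
and it suffices to bound their ideal probabilities.

If $H_i$ accepts $x$, then either $M_i\oplus\pi_i$ accepts $x$ or $R_i(x)$ meets $D_i$. By
(\ref{eq:thin}) and (\ref{eq:quiet}), the ideal probability of (E1) is at most
$\delta+\eps$. By (\ref{eq:quiet}), that of (E2) is at most $\eps$.

For (E3), let $F_{i,\ell}$ be the set of keys $x$ such that $R_i(x)$ has a far cell. It is
determined by $M$, the patches, $i$ and $\ell$, so it is short at every remapping of the
attack. Lemma~\ref{lem:remap}(c) gives $\nu_j(F_{i,\ell})\le\nu_0(F_{i,\ell})+2T\delta$.
Given $x$ and $i$, each cell of $R_i(x)$ is far for at most one $\ell$. Hence
$x\in F_{i,\ell}$ for at most $t$ of the $10t$ values of $\ell$. As $\ell$ is independent of
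$i$, the mean of $\nu_0(F_{i,\ell})$ is at most $1/10$. The ideal probability of (E3) is thus
at most $1/10+2T\delta$.

\paragraph*{The fourth event}
Event (E4) is not short, because it depends on all the changed cells. Here we use the
freedom to choose $W$ in Lemma~\ref{lem:sample}. The indices of our test are the pairs
$(c,J)$, where $c$ is a cell and $J$ is a dyadic subinterval of $[0,G)$. Entry $(c,J)$ of
$g(j,x)$ is
\[
\frac1{t\lambda}\,\Pr_{\ell,i}\bigl(j\le i,\ i\in J,\
c\in R_i(x)\setminus\dom\pi_i,\ c\text{ is near}\ \big|\ j\bigr).
\]
Each $i$ lies in $\lambda$ dyadic intervals and $|R_i(x)|\le t$, so the entries add up to at
most 1. Once $c$, $x$, $j$ and $\ell$ are fixed, $c$ can be near only if $i$ falls in one
particular $(\ell-1)$-block. Hence $\theta_g\le1/(t\lambda B)$. We take $s=\lambda vL$. The
test $(g,s)$ needs only the patches as advice, so it is short.

For a changed cell $c$, let $e(c)$ be the least $i$ with $c\in W_i$. Partition $[e(c),G)$ into
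at most $\lambda$ dyadic intervals $J$, and let $\widetilde W$ contain all the resulting pairs
$(c,J)$. By $(**)$, $|\widetilde W|\le s$. Now let $Z$ be the number of near cells in
$R_i(x)\cap D_i$ if $j\le i$, and zero otherwise. Then
\[
\Ex(Z\mid j,x)=t\lambda\cdot g(j,x)[\widetilde W].
\]
By (\ref{eq:quiet}), the ideal mean of $Z$ is at most $t\eps$. Its real mean, which bounds the
real probability of (E4), is therefore at most
\[
t\eps+t\lambda\left(\sqrt{\frac{2v}{tB}}+\frac\delta2\right)
\le t\eps+\frac1{10}+T\delta .
\]

Adding up the real probabilities of the four events, we obtain
\[
\frac12\le(t+2)\eps+\frac15+(3T+4)\delta\le\frac1{10}+\frac15+\frac1E ,
\]
which is false. So some outcome stops, and since $G\le P$ we have the following.

\begin{lemma}\label{lem:one}
Attack $\mathcal A_1(K)$ forces one probe. It draws at most $KN_1$ keys and makes at most
$tG$ remappings, each to $PK$ columns.
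\end{lemma}

\subsection{Forcing More Probes}

We now prove by induction that $\mathcal A_r(K)$ forces $r$ probes, draws at most $KN_r$ keys,
and always remaps to at least $PK$ columns. The plan is to run $E$ attacks $\mathcal A_r$ of
decreasing size. For one of them, the first new cell that a query reads will rarely be among the
$r$ cells which that attack forces.

Let $Q=PN_r$. For $0\le j\le E+1$, define
\[
K_j=KQ^{4E+2-2j},\qquad\theta_j=Q^{-2j},\qquad
k_j=\frac{K_j\theta_j}{Q},\qquad\rho_j=\frac{Q}{K_j}.
\]
Attack $\mathcal A_{r+1}(K)$ has phases $j=1,\ldots,E$, each with two steps.
\begin{enumerate}
\item Take every distinct function that has been remapped since this attack began, including
inside recursive calls, and remap it to $k_j$ columns.
\item Run $\mathcal A_r(K_j)$.
\end{enumerate}

The numbers $k_j$ decrease, $PK_j\ge k_j$, and $k_E=KQ\ge PK$. So every remapping up to the end
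of phase $j$ uses at least $k_j\ge PK$ columns. The number of keys drawn is at most
$\sum_jK_jN_r\le KQ^{4E+1}\le KN_{r+1}$. Let $V_j$ be the set of cells changed in phase $j$, and
let $s_j=vK_jN_r$. From $(**)$ and the definitions,
\begin{equation}\label{eq:sizes}
|V_j|\le s_j\le\frac{\delta^2}{2}\,QK_j
\qquad\text{and}\qquad
\rho_{j-1}=\frac{\theta_{j+1}}{k_j}=\frac1{QK_j}.
\end{equation}

Let $M$ and $M'$ be the memories before and after the attack, and $W=\bigcup_jV_j$. Fix a patch
$\pi$ of size at most $K$ such that $M^*=M'\oplus\pi$ is valid, and let $H=M\oplus\pi$.

Number all the remappings of the attack $1,2,\ldots$, including those in recursive calls.
Remapping $a$ uses a function $\phi_a$ and replaces distribution $\mu_{a-1}$ by $\mu_a$. Let
$a_j$ be the number of remappings made before step 2 of phase $j$. Let $a_{E+1}$ be their total
number, and $\mu=\mu_{a_{E+1}}$ the final distribution.

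\paragraph*{Popular cells}
Let $f$ be one of the $t$ functions $pr^H_h$. We measure the popularity of a cell in the whole
distribution and inside a column, respectively, by
\[
p(c)=\mu_0(f=c)\qquad\text{and}\qquad
q_a(x)=\mu_{a-1}\bigl(f=f(x)\mid\phi_a=\phi_a(x)\bigr).
\]
We set $q_a(x)=0$ if the condition has probability zero. For $1\le j\le E+1$, let
\[
L_j=\{x,\ q_a(x)>\theta_j\text{ for some }a\le a_j\}.
\]
Since $\theta_j$ decreases, $L_1\subseteq L_2\subseteq\cdots\subseteq L_{E+1}$.

A cell $c$ is \emph{popular} in phase $j$ if $p(c)>\rho_j$, or if $c=f(x)$ for some $x\in L_j$ in
the support of $\mu_{a_j}$. There are at most $1/\rho_j=K_j/Q$ cells of the first kind. By step 1,
each $\phi_a$ with $a\le a_j$ has at most $k_j$ columns that meet that support. Each such column
contributes at most $1/\theta_j$ cells. So there are at most $Tk_j/\theta_j=TK_j/Q$ cells of the
second kind. Let $C_j$ be the set of cells popular in phase $j$ for any of the $t$ choices of $f$.

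\paragraph*{Using the induction}
Let $\pi^{(j)}$ be the patch that copies from $M^*$ the cells of
\[
\dom\pi\ \cup\ C_j\ \cup\ V_{j+1}\cup\cdots\cup V_E .
\]
By (\ref{eq:sizes}), the later phases contribute at most $2K_j/Q$ cells, and $K\le K_j/Q$. The size
of $\pi^{(j)}$ is thus at most $(3+t(T+1))K_j/Q\le K_j$. Applied to the memory at the end of phase
$j$, this patch yields exactly $M^*$, which is valid for $\mathcal A_r(K_j)$.

By induction, some distribution $\mu_{z_j}$ current during that call, so that
$a_j\le z_j\le a_{j+1}$, has the following property. With probability at least $\eps_r$, a query on
$M^*$ probes $r$ distinct cells of $V_j\setminus(C_j\cup\dom\pi)$.

\paragraph*{Unpopular cells are rarely hit}
We claim that, for each $f=pr^H_h$,
\begin{equation}\label{eq:three}
\sum_{j=1}^E\mu_{z_j}(f\in V_j\setminus C_j)\le3 .
\end{equation}
Take $x$ in the support of $\mu_{z_j}$ with $f(x)\in V_j\setminus C_j$. It is also in the support of
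$\mu_{a_j}$, so $x\notin L_j$ and $p(f(x))\le\rho_j$. Hence it falls in one of the three cases below.
The advice used in each case is $\pi$ and a few indices, which every remapping of the attack allows.

\begin{enumerate}
\item $\rho_{j-1}<p(f(x))\le\rho_j$. The set of keys with this property depends only on the advice
and on the history before the attack, so it is short at every remapping. By
Lemma~\ref{lem:remap}(c), its probability under $\mu_{z_j}$ exceeds that under $\mu_0$ by at most
$2T\delta$. These sets are disjoint for different $j$. This case contributes at most $1+2ET\delta$ to
the sum.

\item $x\notin L_j$, and $q_a(x)>\theta_{j+1}$ for some $a\le z_j$. The set of keys with this property
is short at every remapping after the $z_j$th. So its probability under $\mu_{z_j}$ exceeds that under
$\mu$ by at most $2T\delta$. It is contained in $L_{j+1}\setminus L_j$, and these differences are
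disjoint. This case also contributes at most $1+2ET\delta$.

\item $f(x)\in V'=\{c\in V_j,\ p(c)\le\rho_{j-1}\}$, and $q_a(x)\le\theta_{j+1}$ for all $a\le z_j$.
Let $f_a$ be the restriction of $f$ to the keys on which $q_1,\ldots,q_a$ are all at most
$\theta_{j+1}$, so $f_0=f$. The pair $(f_a,s_j)$ is short at remapping $a$. By the definition of $q_a$,
it meets the condition of Lemma~\ref{lem:remap}(d) with $\theta=\theta_{j+1}$. For $a\le z_j$ we obtain,
using (\ref{eq:sizes}),
\[
\mu_a(f_a\in V')\le\mu_{a-1}(f_a\in V')+\sqrt{2s_j\theta_{j+1}/k_j}+\delta
\le\mu_{a-1}(f_{a-1}\in V')+2\delta .
\]
Initially $\mu_0(f\in V')\le|V_j|\rho_{j-1}\le\delta$. Hence $\mu_{z_j}(f_{z_j}\in V')\le3T\delta$, and
this case contributes at most $3ET\delta$.
\end{enumerate}
The total is at most $2+7ET\delta\le3$, which proves (\ref{eq:three}).

\paragraph*{The extra probe}
Add (\ref{eq:three}) over the $t$ functions $f$. There is a phase $j$ such that, under $\mu_{z_j}$, the
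set $R^H(x)$ meets $V_j\setminus C_j$ with probability at most $3t/E=\eps/(2t)$. Thus, with probability
at least $\eps_r-\eps/(2t)=\eps_{r+1}$, the query $x$ probes $r$ distinct cells of
$V_j\setminus(C_j\cup\dom\pi)$ on $M^*$, and none of them is in $R^H(x)$.

Those $r$ cells belong to $W\setminus\dom\pi$, outside which $H$ and $M^*$ agree. By $(*)$, the first
cell of $W\setminus\dom\pi$ that the query probes on $M^*$ does belong to $R^H(x)$. It is therefore
different from the other $r$, and the induction is complete.

It remains to count the remappings. New functions arise only in calls to $\mathcal A_1$, and
$\mathcal A_{r+1}$ makes $E^r$ such calls. If $T_r$ is the maximum number of remappings in
$\mathcal A_r$, then $T_1\le tG$ and $T_{r+1}\le E(T_r+tGE^r)$. This gives
$T_r\le tG(2E^2)^{r-1}\le T$, whatever the outcome of the draws.

\begin{lemma}\label{lem:many}
For $1\le r\le t+1$, attack $\mathcal A_r(K)$ forces $r$ probes. It draws at most $KN_r$ keys and makes at
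most $T$ remappings, each to at least $PK$ columns.
\end{lemma}

\subsection{The Trade-off} \label{sec:trade}

Assume (\ref{eq:assume}), and run $\mathcal A_{t+1}(K)$ with $K=\lfloor n/N^2\rfloor\ge1$, starting from
the empty set and the uniform distribution. There are at most $T$ remappings, each to at least
$PK\ge n/N^2$ columns, as required for (\ref{eq:thin}). At most $n/N$ keys are drawn, so the dictionary
works correctly and its final memory is valid. Apply Lemma~\ref{lem:many} with the empty patch. Since
$\eps_{t+1}>0$, some query probes $t+1$ distinct cells, a contradiction.

Both conditions in (\ref{eq:assume}) follow from $\Lambda\ge3(T+1)\lg N/\lg w$. We conclude that
\begin{equation}\label{eq:final}
\Lambda\le(2tv)^{O(t)},
\end{equation}
and taking $v=u$ gives our main result.

\begin{theorem}\label{thm:worst}
Consider a deterministic dictionary for up to $n$ keys from a universe of size $n\sigma$, stored in
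$S\ge n$ cells of $w$ bits. If every query probes at most $t$ cells and every insertion changes at most
$u$ cells, then
\[
t\lg(2tu)=\Omega(\lg\Lambda),\qquad\text{where }
\Lambda=\min\left(\frac{\lg n}{\lg w},\ \frac{\lg\sigma}{\lg(wS/n)}\right).
\]
\end{theorem}

When $\Lambda=\lg^{\Omega(1)}n$, insertion time $(\lg\lg n)^{O(1)}$ implies query time
$\Omega(\lg\lg n/\lg\lg\lg n)$. At the other end, constant query time implies insertion time
$\lg^{\Omega(1)}n$.

\section{Amortization and Randomization} \label{sec:ext}

\subsection{Amortized Time}

Suppose now only that every sequence of at most $n$ operations, starting from the empty set, costs at
most $un$ probes. Both reads and writes count, and queries may write. The dictionary could then save time
during a large phase and spend it during a small one. We make it spend its savings early.

Call a sequence of operations \emph{$c$-calm} if every extension by $\ell$ operations, up to a total length
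of $n$, costs at most $c\ell$ additional probes. To \emph{drain at rate $c$} is to append violating
extensions, chosen by a fixed rule, until the sequence is $c$-calm. This terminates because the length is
bounded. If it appends $\ell$ operations, they cost at least $c\ell$.

Set $t=4u$, $A=E^t$ and $v=12uA$, and let $c_a=2u(1+a/A)$ for $0\le a\le A$. The adversary first drains at
rate $c_0=2u$, which takes at most $n/2$ operations. Then it runs the attack of Section~\ref{sec:trade},
which calls $\mathcal A_1$ exactly $A$ times. During the $a$th call, it drains at rate $c_a$ right after
inserting each batch $X_i$. We regard this as part of the insertion, so $M_i$ and $W_i$ are taken after
draining.

\paragraph*{Cost analysis}
The $a$th call starts from a $c_{a-1}$-calm sequence. Suppose that by the end of one of its rounds it has
drawn $L$ keys and drained for $L'$ operations. Its cost so far is at least $c_aL'$ and at most
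$c_{a-1}(L+L')$. Therefore
\[
L'\le\frac{c_{a-1}}{c_a-c_{a-1}}\,L\le2AL .
\]
So it has made at most $3AL$ operations, at a cost of at most $12uAL=vL$. This is $(**)$. By induction on the
rounds, the total length never exceeds $n/2+3An/N<n$, so every batch fits and there is room for one more
operation at the end.

\paragraph*{Queries}
In Sections~\ref{sec:remap} and \ref{sec:lb}, use the following read-only query. It simulates the actual one
for $t$ probes, remembers its own writes instead of performing them, and rejects if it has not finished. The
final sequence is $4u$-calm, so on the final memory every actual query finishes within $t$ probes. Hence that
memory is valid, which is the only use of correctness in the proof. We obtain (\ref{eq:final}) again, now with
$v=(2u)^{O(u)}$.

\begin{theorem}\label{thm:amort}
If a deterministic dictionary, stored in $S\ge n$ cells of $w$ bits, executes every sequence of at most $n$
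insertions and queries on a universe of size $n\sigma$ within $un$ probes, then
$u^2\lg(2u)=\Omega(\lg\Lambda)$.
\end{theorem}

\subsection{Failure Probability of Hash Tables}

Fix constants $t$ and $\alpha>0$. Let $w=\Theta(\lg n)$, $n^{1+\alpha}\le U\le n^{O(1)}$ and
$S=n^{1+o(1)}$. Consider a randomized dictionary with free access to a random string. It \emph{fails} on a
sequence of insertions followed by a query if some operation takes more than $t$ probes or the answer is wrong.

Suppose that it fails on each fixed sequence with probability less than $2^{-n^{1-\beta}}$, for a constant
$0<\beta<1/4$. Let $n'=\lfloor n^{1-2\beta}\rfloor$. There are at most $U^{n'+2}=2^{o(n^{1-\beta})}$ sequences
with up to $n'$ insertions. For large $n$, some random string therefore works for all of them. Fixing it gives a
deterministic dictionary of capacity $n'$, for which $\Lambda\ge\alpha/(3\beta)$ when $n$ is large. This
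contradicts Theorem~\ref{thm:worst} if $\beta$ is small enough.

\begin{theorem}
For the parameters above there is a constant $\beta>0$, depending on $t$ and $\alpha$, such that for large $n$
every randomized dictionary fails with probability at least $2^{-n^{1-\beta}}$ on some sequence of at most $n$
insertions followed by a query.
\end{theorem}

\section{Matching Upper Bound for Constant Time} \label{sec:ub}

We now check that known structures reach constant time whenever our bounds allow it. Assume that $\lg U\le w$
and $\Lambda=O(1)$. P\v{a}tra\c{s}cu and Thorup \cite{PT14} maintain $m$ keys of $w$ bits deterministically, in
$O(m)$ cells and $O(1+\lg m/\lg w)$ time per operation. This settles the case $\lg n=O(\lg w)$.

Otherwise $\lg\sigma=O(\lg(wS/n))$. Cut the universe into at most $n$ intervals of length $\lceil\sigma\rceil$,
and keep one pointer per interval. If $S/n\ge w$, store the keys of each interval in a trie of arity
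$\lfloor S/n\rfloor$. Its height is constant, so an insertion allocates $O(1)$ nodes from initially zero memory,
and the space is $O(S)$.

If $S/n<w$, then each interval holds $w^{O(1)}$ keys, and we store them with the structure of \cite{PT14}. We
rebuild it in a fresh area each time its size doubles. This takes constant amortized time and $O(n)$ cells
overall. Together with Theorem~\ref{thm:amort}, we have the following.

\begin{theorem}
Let $\lg U\le w$ and $S\ge n$. A deterministic dictionary using $O(S)$ cells and constant amortized time per
insertion and query exists if and only if $\Lambda=O(1)$.
\end{theorem}

\section{Conclusions} \label{sec:concl}

We have shown that constant-time dictionaries need randomization, except in the ranges covered by tries and
fusion trees. This holds for worst-case and for amortized time, and makes no assumption on how the keys are
represented. On polynomial universes and in linear space, the deterministic complexity is now known to be
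$(\lg\lg n)^{\Theta(1)}$.

Our bounds locate the threshold for constant time, but they are not known to be tight beyond it. Three questions
stand out.

\begin{enumerate}
\item On polynomial universes, a factor of $\lg\lg n$ separates Theorem~\ref{thm:worst} from the upper bound of
Andersson and Thorup \cite{AT07}. What is the exact complexity?
\item Our amortized bound is only the square root of the worst-case one. The loss comes from the factor $E^t$ that
draining adds to $v$, and we do not know whether it is inherent.
\item With constant-time queries, we prove that insertions need $\lg^{\Omega(1)}n$ time, while Hagerup et al.\
\cite{HMP01} use $O(n^\beta)$. Is polylogarithmic insertion time possible?
\end{enumerate}

\appendix

\section{Proof of the Sampling Lemma} \label{sec:app}

Fix a test $(g,s)$ and write $\theta=\theta_g$. We may assume $\theta>0$. Let
\[
\xi_a=g(Z_a)-\Ex\bigl(g(Z_a)\mid Z_1,\ldots,Z_{a-1}\bigr)
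\qquad\text{and}\qquad\Delta_a=\xi_1+\cdots+\xi_a .
\]
We always have $\|\xi_a\|_1\le2$. Given the past, $\xi_a$ has mean zero, and the mean of $\|\xi_a\|_2^2$ is at most
that of $\|g(Z_a)\|_2^2\le\theta$.

Let $\alpha=\sqrt{k\theta/(2s)}$ and $\psi(y)=\sqrt{y^2+\alpha^2}-\alpha$. This function satisfies
$\psi(0)=0$, $\psi(y)\ge\max(0,|y|-\alpha)$, $|\psi'|\le1$ and $\psi''\le1/\alpha$. Let $\Psi_a$ be the sum of
$\psi$ over the entries of $\Delta_a$. Then $|\Psi_a-\Psi_{a-1}|\le2$, and by Taylor's theorem
\[
\Ex(\Psi_a-\Psi_{a-1}\mid Z_1,\ldots,Z_{a-1})\le\frac{\theta}{2\alpha}.
\]

The Azuma--Hoeffding inequality says that a sum of $k$ random variables, each confined to an interval of length
$d$, exceeds the sum of their conditional means by more than $y$ with probability at most $e^{-2y^2/(kd^2)}$. Take
$d=4$ and $y=\delta k/2$. Except with probability $e^{-\delta^2k/32}$, we get
$\Psi_k\le k\theta/(2\alpha)+\delta k/2$. In that case every set $W$ of at most $s$ indices satisfies
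\[
|\Delta_k[W]|\le\Psi_k+\alpha s\le\sqrt{2sk\theta}+\frac{\delta k}{2},
\]
which is the desired bound after dividing by $k$.

Finally, since $\delta\le1/64$ and $\delta^2k\ge\delta^{-2}$, the probability that some test fails is at most
$2^{\delta^3k+1}e^{-\delta^2k/32}\le2e^{-\delta^2k/64}\le1/4$. This proves Lemma~\ref{lem:sample}.

\end{document}
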